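\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amsfonts,amssymb,esint}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}^n}
\newcommand{\dist}{{\rm dist}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\Pf}{\noindent{\bf Proof.} }
\newcommand{\fin}{\hfill$\square$\medskip}

\begin{document}

\title{A Two-Phase Theorem for Cauchy Transforms and Hardy Decompositions
on Arbitrary Interfaces in $\R^{n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two Clifford-valued measures on $\R^{n+1}$ whose Cauchy
transforms live on disjoint sets are mutually singular outside a rectifiable
set of codimension one. It follows that, on an interface with almost no
tangent planes, every continuous function is the sum of two continuous
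functions, each monogenic on one side. On snowflake surfaces, every continuous
vector field is even the sum of two harmonic gradients, with no divergence
free term. We apply the first result to extend the two-phase theorem for
harmonic measure to potentials of signed charges.
\end{abstract}

\maketitle

\section{Introduction}

Splitting a function on a Jordan curve $\Gamma$ into two pieces, one
holomorphic inside and the other outside, is the first step in solving many
boundary problems of complex analysis. When $\Gamma$ is smooth the pieces are
Cauchy integrals, and those of a continuous function may be unbounded. Rough
curves behave better. Namely, consider whether each $f\in C(\Gamma)$ can be
written as
\begin{equation}\label{split}
f=f_++f_-,
\end{equation}
where $f_+$ and $f_-$ are holomorphic on the two sides of $\Gamma$ and
continuous up to $\Gamma$. By a duality argument going back to Browder and
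Wermer \cite{BW}, see also \cite{Bi89}, this is so as soon as the harmonic
measures of the two sides are mutually singular. Bishop, Carleson, Garnett and
Jones \cite{BCGJ} proved that they are singular precisely when the tangent
points of $\Gamma$ have zero length.

In $\R^{n+1}$, holomorphic functions give way to harmonic gradients and, more
generally, to monogenic functions. Baratchart, Dang and Qian \cite{BDQ} showed
that an $L^p$ vector field on a hyperplane, $1<p<\infty$, splits into two
harmonic gradients and a tangent divergence free field, and that two summands
suffice for quaternionic functions on $\R^3$. This Hardy-Hodge decomposition
persists in $L^2$ on Lipschitz surfaces, see \cite{BGK}. On fractal surfaces,
the known monogenic solutions of \eqref{split} require $f$ to be H\"older
continuous, with an exponent that grows with the dimension of the surface, see
\cite{TBA} and its references.

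We ask here on which interfaces in $\R^{n+1}$ all continuous functions split.
The planar criterion turns out to hold in every dimension. Under a thickness
assumption, which all Jordan curves satisfy, \eqref{split} is always solvable
in monogenic functions if and only if the vertices of two-sided cones have
zero $n$-dimensional measure (Theorem \ref{dec}). If the interface is porous
on lines, as snowflake surfaces are, then every continuous vector field is the
sum of two harmonic gradients, so that the third summand of \cite{BDQ}
disappears (Theorem \ref{grad}).

The planar argument rests on the theorem of F. and M. Riesz, by which measures
on $\Gamma$ that annihilate holomorphic functions are absolutely continuous
with respect to harmonic measure. No such link is available in space, and one
has to deal with the annihilating measures themselves. These are vector valued
and have no sign. All we know is that their Cauchy transforms vanish on
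opposite sides of the interface. Our main result, Theorem \ref{main}, says
that this is enough: \emph{if the Cauchy transforms of two measures live on
disjoint sets, then the common part of these measures is equivalent to surface
measure on a rectifiable set}. Nothing is assumed about the sets or the
measures.

For the harmonic measures of two disjoint domains, this statement was
conjectured by Bishop \cite{Bi92}. After work of Kenig, Preiss and Toro
\cite{KPT}, it was proved by Azzam, Mourgoglou, Tolsa and Volberg
\cite{AMT,AMTV}; see \cite{MMP,To26} for later developments. Their proof uses
the positivity of Green functions, the Alt-Caffarelli-Friedman monotonicity
formula, and a rectifiability criterion \cite{GT} which stems from the
solution of the David-Semmes problem. Ours uses none of these, and so gives a
short new proof of their theorem. Its only deep ingredient is the boundedness
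of the Cauchy integral on Lipschitz graphs. The idea of blowing up at a point
where the two measures are proportional comes from \cite{KPT,AMT,TV}.
Building a Lipschitz graph by a stopping time follows the pattern of
\cite{DS,Le}, and the Riesz transforms of two harmonic measures were compared,
on more regular domains, in \cite{BH,PT}. The new point is that we estimate
only the \emph{error} in the blow-up, and that we do so with respect to
surface measure on the graph, not with respect to the unknown measure. The
proofs are valid for $n\geq1$, but we claim novelty only for $n\geq2$.

Section \ref{prelim} fixes notation and contains a blow-up lemma and the
construction of the graph. In Section \ref{sdec} we prove the two-phase
theorem and the decomposition of continuous functions. Section \ref{var}
treats harmonic gradients and $L^p$ spaces, and Section \ref{spot} gives the
application to Newton potentials.

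\section{Preliminaries}\label{prelim}

Let $n\geq1$. We write $Cl$ for the real Clifford algebra generated by
${\bf e}_1,\dots,{\bf e}_{n+1}$, with
${\bf e}_i{\bf e}_j+{\bf e}_j{\bf e}_i=-2\delta_{ij}$, see \cite{GM}. Its
canonical basis is orthonormal for the inner product
$\langle\cdot,\cdot\rangle$, the scalar part of $a$ is ${\rm Sc}\,a$, and the
span of the ${\bf e}_j$ is identified with $\R^{n+1}$. For $v\in\R^{n+1}$ and
$a,b\in Cl$ one has
\[
v^2=-|v|^2,\qquad \langle va,b\rangle=-\langle a,vb\rangle,\qquad |va|=|v||a|.
\]
The Dirac operator $D=\sum{\bf e}_j\partial_j$ acts from the left. It is
formally self-adjoint and $D^2=-\Delta$. A function $F$ is \emph{monogenic}
where $DF=0$, and its components are then harmonic.

Balls $B(x,r)$ are open, $\B=B(0,1)$, and $\fint$ is the mean with respect to
Lebesgue measure. We let $\HH$ be Hausdorff measure, and we call
\emph{Lipschitz graph} any rotated graph of a Lipschitz function
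$\R^n\to\R$. The letter $c$ stands for positive constants which may change
from line to line. Two functions $F_+,F_-$ are said to be \emph{disjoint} if
$|F_+||F_-|=0$ a.e. for Lebesgue measure. This property passes to limits in
$L^1_\loc$.

Unless otherwise stated, measures are finite and $Cl$-valued. We denote by
$|\nu|$ the variation of $\nu$, by $\|\nu\|$ its mass, and we set
$\nu_{x,r}(A)=\nu(x+rA)$. The \emph{common part} $|\nu_+|\wedge|\nu_-|$ is the
largest measure dominated by both $|\nu_+|$ and $|\nu_-|$. If $\lambda$ is a
positive measure, the differentiation theorem \cite[Ch. 2]{Ma} gives, for
$\lambda$-a.e. $x$ and with $a=(d\nu/d\lambda)(x)$,
\begin{equation}\label{diff}
\lim_{r\to0}\frac{|\nu-a\lambda|(B(x,r))}{\lambda(B(x,r))}=0,\qquad
\liminf_{r\to0}\frac{\lambda(B(x,r))}{r^{n+1}}>0.
\end{equation}

Let $K(x)=x/(\omega_n|x|^{n+1})$, where $\omega_n$ is the area of the unit
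sphere. This is the gradient of the fundamental solution of $\Delta$. The
\emph{Cauchy transform} of $\nu$ is
\[
\CC\nu(x)=-\int K(x-y)\,d\nu(y).
\]
It satisfies $D\CC\nu=\nu$ and $\CC(\nu_{x,r})=r^n(\CC\nu)(x+r\,\cdot)$, and
$\CC$ is formally self-adjoint. By Liouville's theorem, $F=\CC(DF)$ when $F$
has compact support. For a real measure $\mu$ we put $R\mu=K*\mu$, so that
$\CC(a\mu)=-(R\mu)a$ for $a\in Cl$. As $K$ is locally integrable,
\begin{equation}\label{L1}
\int_{B(x,r)}|\CC\nu|\leq c\,r\|\nu\|.
\end{equation}
Approximating $K$ in $L^1_\loc$ by continuous kernels, we see that
$\CC\nu_j\to\CC\nu$ in $L^1_\loc$ whenever $\nu_j\to\nu$ weak-$*$ with
supports in a fixed ball. On a ball $B$, a function $F$ differs from
$\CC(DF|_B)$ by a monogenic function. Hence we have the following compactness
property.
\begin{enumerate}
\item[(C)] If $F_j$ is bounded in $L^1_\loc$ and the measures $|DF_j|$ are
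locally uniformly bounded, then a subsequence of $F_j$ converges in
$L^1_\loc$.
\end{enumerate}

Let $\CC_r\nu(x)$ be the Cauchy integral restricted to $|x-y|>r$, and put
$\CC_*\nu=\sup_r|\CC_r\nu|$ and $M\nu(x)=\sup_r r^{-n}|\nu|(B(x,r))$. Using
\eqref{L1} for $|x-y|\leq2r$, and the bound $|\nabla K(x)|\leq c|x|^{-n-1}$
elsewhere, we get
\begin{equation}\label{osc}
\fint_{B(x,r)}|\CC\nu-\CC_{2r}\nu(x)|\leq c\,M\nu(x).
\end{equation}
Let $\Gamma$ be a graph with Lipschitz constant at most $\sqrt n$. The Cauchy
integral is bounded on $L^2(\HH|_\Gamma)$ by \cite{CMM}. Consequently, for
every finite measure $\nu$ on $\R^{n+1}$, not necessarily carried by $\Gamma$,
one has $\HH\{x\in\Gamma:\CC_*\nu(x)+M\nu(x)>t\}\leq c\|\nu\|/t$ with $c=c(n)$,
see \cite{NTV} or \cite[Ch. 2]{To14}. In view of \eqref{osc},
\begin{equation}\label{weak}
\HH\Big\{x\in\Gamma:\ \sup_{r>0}\fint_{B(x,r)}|\CC\nu|>t\Big\}
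\leq c\,\frac{\|\nu\|}{t}.
\end{equation}

Our first lemma produces blow-ups with no help from the maximum principle. It
will be used with $L$ equal to the identity and with $L={\rm Sc}$.

\begin{lemma}\label{blow}
Let $L:Cl\to Cl$ be linear and $a_\pm\in Cl$. For each $j$, let $\nu^j_\pm$ be
measures such that the functions $U^j_\pm=L\CC\nu^j_\pm$ are disjoint. Let
$\lambda_j$ be a positive measure and $x_j$ a point with
$\liminf_{r\to0}r^{-n-1}\lambda_j(B(x_j,r))>0$. Assume that
\[
\lim_{j\to\infty}\ \limsup_{r\to0}
\frac{|\nu^j_\pm-a_\pm\lambda_j|(B(x_j,r))}{\lambda_j(B(x_j,r))}=0.
\]
Then there are radii $r_j\to0$ such that, with $t_j=\lambda_j(B(x_j,r_j))$ and
\[
\mu_j=t_j^{-1}(\lambda_j)_{x_j,r_j}|_\B,\qquad
V^j_\pm=t_j^{-1}r_j^n\,U^j_\pm(x_j+r_j\,\cdot),
\]
the following holds along a subsequence.
\begin{enumerate}
\item[(i)] The $\mu_j$ converge weak-$*$ to a measure $\mu$ with $\mu(\B)>0$,
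and
\begin{equation}\label{rep}
V^j_\pm=L\CC(a_\pm\mu_j+\eta^j_\pm)+h^j_\pm\quad\mbox{in }\B,
\end{equation}
where $\eta^j_\pm=t_j^{-1}(\nu^j_\pm)_{x_j,r_j}|_\B-a_\pm\mu_j$ tends to $0$
in norm and $h^j_\pm$ is harmonic.
\item[(ii)] In $L^1_\loc(\B)$, either one of the sequences $V^j_+$, $V^j_-$
tends to $0$, or both converge.
\end{enumerate}
\end{lemma}

\Pf Fix $j$ and write $B_r=B(x_j,r)$. The product
\[
\Pi(r)=\lambda_j(B_r)\prod_\pm\Big(r\lambda_j(B_r)+\int_{B_r}|U^j_\pm|\Big)
\]
is at least $c_jr^{3n+5}$ for small $r$. Hence, with $\Lambda=2^{3n+6}$, there
are arbitrarily small $r$ such that $\Pi(r)\leq\Lambda\Pi(r/2)$. We take for
$r_j$ such a radius, so small that $r_j\to0$ and $\|\eta^j_\pm\|\to0$. The
three factors of $\Pi$ are nondecreasing, so each of them obeys the same
doubling inequality at $r_j$. After rescaling, this gives
$\mu_j(\B/2)\geq1/\Lambda$ and
\begin{equation}\label{doub}
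N^j_\pm:=1+\|V^j_\pm\|_{L^1(\B)}\leq\Lambda\big(1+\|V^j_\pm\|_{L^1(\B/2)}\big).
\end{equation}
As $\mu_j$ is a probability measure, (i) follows, with $h^j_\pm$ the
contribution of the part of $\nu^j_\pm$ lying outside $B(x_j,r_j)$.

The first term on the right of \eqref{rep} converges in $L^1(\B)$, and the
harmonic functions $h^j_\pm/N^j_\pm$ are bounded in $L^1(\B)$. We may thus
assume that $V^j_\pm/N^j_\pm\to W_\pm$ in $L^1_\loc(\B)$ and that $N^j_\pm$
has a limit in $[1,\infty]$. If both limits are finite we are done. If, say,
$N^j_+\to\infty$, then $W_+$ is harmonic, and it is not identically zero by
\eqref{doub}. So $W_+\neq0$ a.e., and $W_-=0$ by disjointness. By \eqref{doub}
again, $N^j_-$ cannot tend to $\infty$. Therefore $V^j_-\to0$. \fin

Next we study subharmonic functions whose gradient nearly takes only two
values. Given a unit vector $e$ and $s\in\R$, we let $\chi_s$ be the indicator
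of the half-space $\{x\cdot e>s\}$.

\begin{lemma}\label{rigid}
For each $\tau>0$ there is $\delta=\delta(n,\tau)>0$ such that, if $u$ is
subharmonic in $B(z,2r)$ and
$\fint_{B(z,2r)}\dist(\nabla u,\{0,e\})\leq\delta$, then
$\fint_{B(z,r)}|\nabla u-\chi_se|\leq\tau$ for some $s\in\R$.
\end{lemma}

\Pf We may fix $e$ and take $z=0$, $r=1$. Suppose that $u_k$ are
counterexamples with $\delta=1/k$. Then $\nabla u_k$ is bounded in
$L^1(B(0,2))$. Testing against cutoff functions, we find that the positive
measures $\Delta u_k=-D\nabla u_k$ are locally uniformly bounded. By (C), a
subsequence of $\nabla u_k$ converges in $L^1_\loc$. Its limit is the gradient
of a subharmonic function $u$, and it takes values in $\{0,e\}$. Thus $u$
depends only on $x\cdot e$, and is a convex function of this variable. Hence
$\nabla u=\chi_se$ for some $s$, a contradiction. \fin

\begin{lemma}\label{graph}
There is $\varepsilon=\varepsilon(n)\in(0,1/10)$ with the following property.
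Let $e$ be a unit vector, let $u$ be subharmonic in $B(0,8)$, and let
$\eta_\pm$ be measures with $\|\eta_+\|+\|\eta_-\|\leq\varepsilon$. Assume that
\begin{equation}\label{hyp}
\dist(\nabla u,\{0,e\})\leq\varepsilon+|\CC\eta_+|+|\CC\eta_-|\quad
\mbox{a.e. in }B(0,8),
\end{equation}
and that $1/3\leq\fint_\B e\cdot\nabla u\leq2/3$. Then there is a Lipschitz
graph $\Gamma$ such that $\limsup_{r\to0}r^{-n}\Delta u(B(x,r))>0$ for all $x$
in a subset of $\Gamma$ of positive $\HH$-measure.
\end{lemma}

\Pf We use orthonormal coordinates $x=(x',x\cdot e)\in\R^n\times\R$. Choose
$\tau=\tau(n)<4^{-n-1}/3$ so small that the following two implications hold
for all $z,r,s$ and all $v$ subharmonic in $B(z,3r)$:
\begin{eqnarray}
\fint_{B(z,r)}|\chi_{z\cdot e}-\chi_s|\leq2\cdot6^{n+1}\tau
&\Longrightarrow&|s-z\cdot e|\leq r/30,\label{ta}\\
\fint_{B(z,3r)}|\nabla v-\chi_{z\cdot e}\,e|\leq2^{n+1}\tau
&\Longrightarrow&\Delta v(B(z,r))\geq c\,r^n.\label{tb}
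\end{eqnarray}
The first is clear. For the second, let $z=0$, $r=1$, and fix a bump function
$0\leq\varphi\leq1$ supported in $\B$ with $\varphi(0)=1$. Then
$\int\varphi\,d\Delta v=-\int\nabla\varphi\cdot\nabla v$ differs by $O(\tau)$
from $\int_{\R^n}\varphi(x',0)\,dx'>0$. Let $\delta$ correspond to $\tau$ in
Lemma \ref{rigid}.

\emph{Step 1: a tree of cubes.} Let $Q_0\subset\R^n$ be the half-open cube of
diameter $1$ centered at $0$. For a dyadic subcube $Q$, let $x'_Q$ be its
center and $\rho_Q$ its diameter. We shall select some of these cubes and give
them heights $s_Q$, in such a way that, with $z_Q=(x'_Q,s_Q)$ and
$B_Q=B(z_Q,3\rho_Q)$,
\begin{equation}\label{good}
\fint_{B_Q}|\nabla u-\chi_{s_Q}e|\leq2^{n+1}\tau.
\end{equation}
By \eqref{hyp} and \eqref{L1}, Lemma \ref{rigid} applies in $B(0,8)$ if
$\varepsilon$ is small. It gives $s$ with
$\fint_{B(0,4)}|\nabla u-\chi_se|\leq\tau$. Since $4^{n+1}\tau<1/3$, our last
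assumption forces $0<\fint_\B\chi_s<1$, that is, $|s|<1$. We select $Q_0$ and
put $s_{Q_0}=s$, so that \eqref{good} holds for $Q_0$.

A selected cube $Q$ is called \emph{terminal} if
\begin{equation}\label{stop}
\fint_{B(z_Q,6\rho_Q)}\dist(\nabla u,\{0,e\})>\delta,
\end{equation}
and then none of its proper subcubes is selected. If $Q$ is not terminal,
Lemma \ref{rigid} gives $s$ with $\fint_{B_Q}|\nabla u-\chi_se|\leq\tau$. We
then select all the children $Q'$ of $Q$, and put $s_{Q'}=s$. By \eqref{good}
and \eqref{ta},
\begin{equation}\label{child}
|s_{Q'}-s_Q|\leq\rho_Q/10.
\end{equation}
Hence $B_{Q'}\subset B_Q$, and \eqref{good} holds for $Q'$. Summing
\eqref{child}, we also see that all heights are less than $6/5$ in modulus and
that the balls in \eqref{stop} stay in $B(0,8)$.

We claim that, if $Q,P$ are selected, have the same diameter $\rho$, and touch
(that is, their closures meet), then
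\begin{equation}\label{touch}
|s_Q-s_P|\leq\rho/10.
\end{equation}
This is trivial if $Q=P$. Otherwise their parents touch, so
$|s_Q-s_P|\leq6\rho/10$ by induction and \eqref{child}. Thus
$|z_Q-z_P|\leq2\rho$ and $B(z_Q,\rho)\subset B_Q\cap B_P$. Applying
\eqref{good} to both cubes, and then \eqref{ta} on $B(z_Q,\rho)$, we obtain
\eqref{touch}.

\emph{Step 2: the graph.} The terminal cubes are pairwise disjoint. Let $S$ be
the complement of their union in $Q_0$. Every dyadic cube containing a point
$x'\in S$ is selected, and we let $g(x')$ be the limit of the heights of these
cubes. For terminal $Q$ we put $g(x'_Q)=s_Q$. By \eqref{child},
\begin{equation}\label{near}
|g(x')-s_Q|\leq\rho_Q/5
\end{equation}
whenever $Q$ is selected and $g$ is defined at $x'\in Q$.

Let $x'\neq y'$ be points where $g$ is defined. Consider the last generation
in which they lie in selected cubes $Q\ni x'$ and $P\ni y'$ that touch, and
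let $\ell=\rho_Q/\sqrt n$ be the side length of these cubes. By \eqref{touch}
and \eqref{near}, $|g(x')-g(y')|\leq\rho_Q/2$. If $Q$ is terminal, then $x'$
is its center and $y'\notin Q$, so $|x'-y'|\geq\ell/2$. The same holds if $P$
is terminal. If neither is, then the children containing $x'$ and $y'$ are
selected and do not touch, so again $|x'-y'|\geq\ell/2$. Thus $g$ is
$\sqrt n$-Lipschitz. We extend it to $\R^n$ with the same constant, and let
$\Gamma$ be its graph.

\emph{Step 3: few cubes are terminal.} Let $Q$ be terminal and let
$x\in\Gamma$ lie above $Q$. Since $z_Q\in\Gamma$, we have
$B(z_Q,6\rho_Q)\subset B(x,(n+6)\rho_Q)$. If $\varepsilon\leq\delta/2$, it
follows from \eqref{hyp} and \eqref{stop} that the mean of
$|\CC\eta_+|+|\CC\eta_-|$ on the larger ball exceeds $c\delta$. By
\eqref{weak}, the terminal cubes have total measure at most
$c\,\varepsilon/\delta$. For small $\varepsilon$, the set $S$ therefore has
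positive measure.

Finally, let $x=(x',g(x'))$ with $x'\in S$. For each dyadic cube $Q\ni x'$ we
have $B(z_Q,\rho_Q)\subset B(x,2\rho_Q)$ by \eqref{near}. Hence
$\Delta u(B(x,2\rho_Q))\geq c\rho_Q^n$ by \eqref{good} and \eqref{tb}. \fin

\section{The Two-Phase Theorem and the Hardy Decomposition of Continuous
Functions}\label{sdec}

\begin{theorem}\label{main}
Let $O\subset\R^{n+1}$ be open, and let $F_+,F_-\in L^1_\loc(O,Cl)$ be disjoint
functions such that $\nu_\pm=DF_\pm$ are locally finite measures. Then there
is a Borel set $J\subset O$, contained in countably many Lipschitz graphs,
such that $|\nu_+|\wedge|\nu_-|$ and $\HH|_J$ are mutually absolutely
continuous. Moreover, for each $x\in J$ there are a unit vector $e$ and
nonzero $p_\pm\in Cl$ such that, as $r\to0$,
\begin{equation}\label{jump}
F_\pm(x+r\,\cdot)\to p_\pm1_{\{\pm y\cdot e>0\}}\ \mbox{ in }L^1_\loc,\qquad
r^{-n}|\nu_\pm|_{x,r}\to|p_\pm|\,\HH|_{e^\perp}\ \mbox{ vaguely}.
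\end{equation}
\end{theorem}

\Pf The statement is local, and its hypotheses are preserved under
multiplication by a real cutoff function. So we may assume that $O=\R^{n+1}$
and that $F_\pm=\CC\nu_\pm$ have compact support.

Put $\lambda=|\nu_+|\wedge|\nu_-|$. Among countable unions $\Sigma$ of
Lipschitz graphs, choose one for which the absolutely continuous part
$\lambda_a$ of $\lambda$ with respect to $\HH|_\Sigma$ has the largest mass.
Then $\lambda_s=\lambda-\lambda_a$ is singular to $\HH|_\Gamma$ for every
Lipschitz graph $\Gamma$. By differentiation,
\begin{equation}\label{zero}
\lim_{r\to0}r^{-n}\lambda_s(B(x,r))=0\quad
\mbox{for $\HH$-a.e. $x$ on every Lipschitz graph.}
\end{equation}
In Steps 1 to 3 we suppose that $\lambda_s\neq0$ and derive a contradiction.

\emph{Step 1: blow-up.} Pick a point where \eqref{diff} holds for $\lambda_s$
and both $\nu_\pm$, with derivatives $a_\pm$. As $\lambda_s\leq|\nu_\pm|$, we
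have $|a_\pm|\geq1$. Apply Lemma \ref{blow} at this point, with $L$ the
identity and data independent of $j$. In $\B$ we have
$DV^j_\pm=a_\pm\mu_j+\eta^j_\pm\to a_\pm\mu\neq0$, so neither sequence
$V^j_\pm$ tends to $0$. Thus both converge, to disjoint functions $V_\pm$. By
\eqref{rep}, $h^j_\pm$ converges locally uniformly to a harmonic function
$h_\pm$, and
\begin{equation}\label{lim}
V_\pm=-(R\mu)a_\pm+h_\pm,\qquad DV_\pm=a_\pm\mu\quad\mbox{in }\B.
\end{equation}
Since $|va_\pm|\geq|v|$ for every vector $v$, there are linear maps
$\pi_\pm:Cl\to\R^{n+1}$ of norm at most $1$ with $\pi_\pm(va_\pm)=v$. Put
$k^j_\pm=\pi_\pm h^j_\pm$ and $k_\pm=\pi_\pm h_\pm$. At almost every point one
of $V^j_+$, $V^j_-$ vanishes. Applying the corresponding map $\pi_\pm$ to
\eqref{rep}, we get
\begin{equation}\label{two}
\min_\pm|R\mu_j-k^j_\pm|\leq|\CC\eta^j_+|+|\CC\eta^j_-|\quad\mbox{a.e. in }\B.
\end{equation}
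In the limit, $R\mu(y)\in\{k_+(y),k_-(y)\}$ for a.e. $y\in\B$.

\emph{Step 2: the limit has a jump.} Let $G$ be the open subset of $\B$ where
$k_+\neq k_-$, and let $E=\{R\mu=k_+\}$. We claim that there is a ball $B'$,
with closure in $G$, in which $E$ has neither zero nor full measure.

If not, then $1_E$ is a.e. constant on each component of $G$. So
$R\mu=k_++1_{G'}(k_--k_+)$ a.e. in $\B$, where $G'$ is a union of components
of $G$. This function is locally Lipschitz, because $k_--k_+$ is smooth and
vanishes on $\B\cap\partial G'$. By \eqref{lim}, $V_\pm$ is locally Lipschitz
too. Thus $a_\pm\mu=DV_\pm$ is a function in $\B$, and it vanishes a.e. on
$\{V_\pm=0\}$. These two sets cover almost all of $\B$, so $\mu(\B)=0$. This
contradicts Lemma \ref{blow} and proves the claim.

\emph{Step 3: the jump is present before the limit.} Let $\varepsilon$ be as
in Lemma \ref{graph}. For each small $\rho$, the Lebesgue density theorem and
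continuity give a point $z\in B'$ such that $E$ occupies exactly half of
$B(z,\rho)$. Put $p=k_+(z)-k_-(z)$ and $e=p/|p|$. As $|k_+-k_-|$ is bounded
below on $B'$, we can fix $\rho$ so small that the closure of $B(z,8\rho)$
lies in $\B$ and $|k_\pm-k_\pm(z)|\leq\varepsilon|p|/2$ there. Define $u_j$ in
$B(0,8)$, up to a constant, by
\[
\nabla u_j(y)=|p|^{-1}\big(R\mu_j(z+\rho y)-k_-(z)\big).
\]
In $B(0,8)$, the measure $\Delta u_j$ is a positive multiple of a translated
and dilated copy of $\lambda_s$. In particular $u_j$ is subharmonic. By
\eqref{two}, for large $j$ it satisfies \eqref{hyp} with
$\eta_\pm=|p|^{-1}\rho^{-n}(\eta^j_\pm)_{z,\rho}$, and the mass of these
measures tends to $0$. The $L^1$ limit of $\nabla u_j$ differs from
$1_E(z+\rho\,\cdot)\,e$ by at most $\varepsilon/2$ a.e., so
$\fint_\B e\cdot\nabla u_j\in[1/3,2/3]$ for large $j$. Lemma \ref{graph} now
contradicts \eqref{zero}. Hence $\lambda_s=0$.

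\emph{Step 4: proof of \eqref{jump}.} We know that $\lambda=\theta\,\HH|_J$
for some Borel set $J\subset\Sigma$ and some density $\theta>0$. After
removing a null set from $J$, we have at each $x\in J$ a unit vector $e$,
normal to one of the graphs, and $b_\pm\in Cl$ with $|b_\pm|\geq\theta(x)$,
such that
\[
r^{-n}(\nu_\pm)_{x,r}\to b_\pm\HH|_{e^\perp},\qquad
r^{-n}|\nu_\pm|_{x,r}\to|b_\pm|\,\HH|_{e^\perp}.
\]
This follows by differentiating $\nu_\pm$ with respect to surface measure on
each graph. In particular $M\nu_\pm(x)<\infty$.

By \eqref{osc}, the functions $F_\pm(x+r\,\cdot)-\fint_{B(x,r)}F_\pm$ have
uniformly bounded mean oscillation on all balls centered at $0$. By (C) they
form a relatively compact family in $L^1_\loc$. Put $q_\pm=-eb_\pm\neq0$, so
that $D(q_\pm\chi_0)=b_\pm\HH|_{e^\perp}$. Any limit of the family as $r\to0$
differs from $q_\pm(\chi_0-1/2)$ by an entire monogenic function, which has
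bounded mean oscillation on balls centered at $0$ and zero mean on $\B$. By
the gradient estimate for harmonic functions, it is zero. Thus
\[
F_\pm(x+r\,\cdot)=d_\pm(r)+q_\pm\chi_0+o(1)\quad\mbox{in }L^1_\loc,
\]
where $d_\pm(r)\in Cl$ is continuous in $r>0$. Disjointness on each of the two
half-spaces gives $\min_\pm|d_\pm(r)|\to0$ and
$\min_\pm|d_\pm(r)+q_\pm|\to0$. Since $q_\pm\neq0$, the pair $(d_+,d_-)$
approaches the set $\{(0,-q_-),(-q_+,0)\}$, and by continuity it converges to
one of these two points. This is \eqref{jump}, with $e$ replaced by $-e$ in
the second case. \fin

We turn to the decomposition. For an open set $\Omega$, let $A(\Omega)$ be the
closed subspace of $C_0(\R^{n+1},Cl)$ formed by the functions monogenic in
$\Omega$. Here $C_0$ means continuous and vanishing at infinity.

Let $\Omega_+,\Omega_-$ be disjoint open sets. We call $x$ a \emph{flat point}
if, for some unit vector $e$, the functions $1_{\Omega_\pm}(x+r\,\cdot)$ tend
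to $1_{\{\pm y\cdot e>0\}}$ in $L^1_\loc$ as $r\to0$. We call $x$ a \emph{cone
point} if, for some unit vector $e$, some $\alpha\in(0,1)$ and some $r_0>0$,
\begin{equation}\label{cone}
\{y\in B(x,r_0):\ \pm(y-x)\cdot e>\alpha|y-x|\}\subset\Omega_\pm.
\end{equation}
The $C^1$ harmonic capacity $\kappa(Y)$ of a compact set $Y$ is the supremum
of $\langle\Delta g,1\rangle$ over real $g\in C^1(\R^{n+1})$, harmonic off $Y$,
with $|\nabla g|\leq1$ and $\nabla g(\infty)=0$. We say that $\Omega$ has
\emph{thick complement} if there are $c,r_1>0$ such that
$\kappa(\overline{B(y,r)}\setminus\Omega)\geq c\,r^n$ for all
$y\in\partial\Omega$ and $r<r_1$.

\begin{theorem}\label{dec}
Let $\Omega_\pm\subset\R^{n+1}$ be disjoint open sets and let $X$ be closed.
\begin{enumerate}
\item[(i)] If the flat points in $X$ have zero $\HH$-measure, then for every
$f\in C_0(X,Cl)$ and $\epsilon>0$ there are $f_\pm\in A(\Omega_\pm)$ such that
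\[
f=f_++f_-\ \mbox{ on }X,\qquad\|f_\pm\|_\infty\leq(1+\epsilon)\|f\|_\infty.
\]
\item[(ii)] If the cone points in $X$ have positive $\HH$-measure, then some
$f\in C_0(X,Cl)$ is not the restriction of a member of
$A(\Omega_+)+A(\Omega_-)$.
\item[(iii)] If $\Omega_+$ and $\Omega_-$ have thick complements, then the
conclusion of (i) holds if and only if the cone points in $X$ have zero
$\HH$-measure.
\end{enumerate}
\end{theorem}

\Pf Consider the map $(f_+,f_-)\mapsto(f_++f_-)|_X$ on
$A(\Omega_+)\times A(\Omega_-)$, endowed with the maximum norm. By duality
\cite[Thm. 4.13]{Ru}, it is onto if and only if there is $\gamma>0$ such that
\begin{equation}\label{dual}
\|\nu-\nu_+\|+\|\nu-\nu_-\|\geq\gamma\|\nu\|
\end{equation}
for all $\nu$ carried by $X$ and all $\nu_\pm$ annihilating $A(\Omega_\pm)$.
In that case the image of the open unit ball contains the open ball of radius
$\gamma$.

\emph{Proof of (i).} Let $\nu_\pm$ annihilate $A(\Omega_\pm)$ and put
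$F_\pm=\CC\nu_\pm$. If $\psi$ is a bounded measurable function with compact
support which vanishes on $\Omega_\pm$, then $\CC\psi\in A(\Omega_\pm)$, and so
$\int\langle\psi,F_\pm\rangle=\int\langle\CC\psi,d\nu_\pm\rangle=0$. Thus
$F_\pm=0$ a.e. outside $\Omega_\pm$, and Theorem \ref{main} applies. As
$p_\pm\neq0$ and the sets $\Omega_\pm$ are disjoint, \eqref{jump} shows that
every point of $J$ is flat. Hence $\HH(J\cap X)=0$, so $\nu_+$ and $\nu_-$ are
mutually singular on $X$. For $\nu$ carried by $X$, this gives the inequality
between measures
\begin{equation}\label{pointwise}
|\nu-\nu_+|+|\nu-\nu_-|\geq|\nu|,
\end{equation}
and \eqref{dual} follows with $\gamma=1$.

\emph{Proof of (ii).} In \eqref{cone} we may restrict $(e,\alpha,r_0)$ to a
countable set, and for a fixed triple the condition is closed in $x$. So there
is a compact set $S\subset X$, with $\HH(S)>0$ and diameter less than $r_0/2$,
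on which \eqref{cone} holds with fixed parameters. Let $U_\pm$ be the union of
the corresponding untruncated cones with vertices in $S$. Then $U_+$ is the
region above a Lipschitz graph $\Gamma_+$ in the direction $e$, and $U_-$ is
the region below a Lipschitz graph $\Gamma_-$. Within distance $r_0/2$ of $S$
we have $U_\pm\subset\Omega_\pm$. Points of $S$ belong to neither
$\Omega_+$ nor $\Omega_-$, so $S\subset\Gamma_+\cap\Gamma_-$. The upward unit
normals $N_\pm$ of the two graphs agree a.e. on $S$. By the density theorem we
may assume that $0\in S$ and that
$\HH(B(0,r)\cap\Gamma_\pm\setminus S)=o(r^n)$.

Let $0<t<1/2$ and $0<r<r_0/4$. Take a smooth function $0\leq\varphi\leq1$,
supported in $B(0,r)$ and equal to $1$ on $B(0,r/2)$, with
$|\nabla\varphi|\leq c/r$. Put $K_\pm(y)=K(y\pm tre)$. On the closure of
$U_\pm$, the quantity $|y\pm tre|$ is comparable to $|y|+tr$, and $K_\pm$ is
monogenic near this closure. By the Gauss-Green formula,
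\[
\nu_\pm:=\pm D(1_{U_\pm}\varphi K_\pm)
=\varphi N_\pm K_\pm\,\HH|_{\Gamma_\pm}\ \pm\ 1_{U_\pm}(\nabla\varphi)K_\pm.
\]
If $f\in A(\Omega_\pm)$ and $s>0$ is small, then $f(\cdot\pm se)$ is monogenic
near the support of $1_{U_\pm}\varphi K_\pm$, hence is annihilated by
$\nu_\pm$. Letting $s\to0$, we see that $\nu_\pm$ annihilates $A(\Omega_\pm)$.

The last term in $\nu_\pm$ has mass at most $c$, independently of $t$ and $r$.
For fixed $t$, the mass of $\nu_\pm$ on $\Gamma_\pm\setminus S$ tends to $0$
with $r$, because $|K_\pm|\leq c(tr)^{-n}$ there. On $S$ we have
$|K_+-K_-|\leq c\,tr(|y|+tr)^{-n-1}$, and the integral of this function over
$S$ is at most $c$. Taking $\nu=\nu_+|_S$ and $r$ small, we conclude that the
left side of \eqref{dual} is bounded independently of $t$, whereas
\[
\|\nu\|\geq c\int_{\Gamma_+\cap B(0,r/2)}\frac{d\HH(y)}{(|y|+tr)^n}-1
\geq c\log\frac1t-1.
\]
So \eqref{dual} fails for every $\gamma>0$.

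\emph{Proof of (iii).} In view of (ii) and of the proof of (i), it is enough
to show that each $x\in J$ is a cone point. Let $e$ and $p=p_+$ be as in
\eqref{jump}. Suppose that there are points $y_k\in\partial\Omega_+$ tending
to $x$, with $(y_k-x)\cdot e>|y_k-x|/2$. Put $\rho_k=|y_k-x|/4$ and
$B_k=B(y_k,\rho_k)$. By \eqref{jump}, $|\nu_+|(B_k)=o(\rho_k^n)$ and
$\fint_{B_k}|F_+-p|\to0$. Let $h_k$ be the Cauchy transform of the part of
$\nu_+$ lying outside $B_k$. By \eqref{L1}, $\fint_{B_k}|h_k-p|\to0$. As $h_k$
is harmonic in $B_k$, it follows that $|h_k-p|+\rho_k|\nabla h_k|\to0$
uniformly on $B(y_k,\rho_k/2)$.

By thickness there is $g_k$, admissible in the definition of
$\kappa(\overline{B(y_k,\rho_k/4)}\setminus\Omega_+)$, with
$\langle\Delta g_k,1\rangle\geq c\rho_k^n$. The function
$(\nabla g_k)p=-\CC(p\,\Delta g_k)$ lies in $A(\Omega_+)$, so its integral
against $\nu_+$ is zero. Splitting this integral into the parts over $B_k$ and
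over its complement, we get
\[
\big\langle\Delta g_k,\langle p,h_k\rangle\big\rangle
=\int_{B_k}\langle(\nabla g_k)p,d\nu_+\rangle=o(\rho_k^n).
\]
Let $\varphi_k$ be a cutoff function supported in $B(y_k,\rho_k/2)$, equal to
$1$ on $B(y_k,\rho_k/3)$, with $|\nabla\varphi_k|\leq c/\rho_k$. Then
\[
\big\langle\Delta g_k,\langle p,h_k-p\rangle\big\rangle
=-\int\nabla g_k\cdot\nabla\big(\varphi_k\langle p,h_k-p\rangle\big)
=o(\rho_k^n).
\]
Subtracting gives $|p|^2\langle\Delta g_k,1\rangle=o(\rho_k^n)$, which is
false. Thus, with $\alpha=1/2$ and $r_0$ small, the upper cone in \eqref{cone}
misses $\partial\Omega_+$. It is connected, and it meets $\Omega_+$ because
$x$ is flat, so it lies in $\Omega_+$. The same argument applies to
$\Omega_-$. \fin

\noindent{\bf Remark.} Thickness is a mild requirement.
\begin{itemize}
\item It holds if $B(y,r)\setminus\Omega$ has volume at least $c\,r^{n+1}$, as
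one sees by taking for $\Delta g$ a multiple of the indicator of this set. So
(iii) applies to the two sides of any quasisphere.
\item It holds for both sides of every Jordan curve in the plane. Indeed, for
small $r$ the interior of $B(y,r)\setminus\Omega$ contains an arc of diameter
$r/2$. By \cite{To03} this arc carries a positive measure of mass $cr$ whose
Cauchy transform is bounded by $1$, and it remains to mollify that measure.
Thus (iii) contains the planar criterion recalled in the introduction.
\end{itemize}

\section{Variations}\label{var}

If $f$ is a vector field, the summands given by Theorem \ref{dec} need not be
vector valued. To obtain harmonic gradients we assume more. A closed set $X$
is \emph{porous on lines}, in the terminology of \cite{Co}, if there is
$\theta>0$ such that each segment $I$ of length $|I|\leq1$ contains a point at
distance at least $\theta|I|$ from $X$.

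Hypersurfaces of this kind exist in every dimension. For $\beta<1$ close to
$1$, David and Toro \cite{DT} constructed maps $\Phi:\R^n\to\R^{n+1}$ such
that $|\Phi(x)-\Phi(y)|$ is comparable to $|x-y|^\beta$. Suppose that a
segment $I$ stays within $\theta|I|$ of the snowflake surface $\Phi(\R^n)$,
with $\theta<1/4$. Pulling back a chain of about $1/\theta$ points along $I$
gives $|I|^{1/\beta}\leq c\,\theta^{-1}(\theta|I|)^{1/\beta}$, which is
impossible for small $\theta$.

\begin{theorem}\label{grad}
Let $X\subset\R^{n+1}$ be closed and porous on lines, and let $\Omega_\pm$ be
disjoint open sets. Then every vector field $f\in C_0(X,\R^{n+1})$ can be
written as
\[
f=\nabla u_++\nabla u_-\quad\mbox{on }X,
\]
where $u_\pm\in C^1(\R^{n+1})$ is harmonic in $\Omega_\pm$, its gradient
vanishes at infinity, and $\|\nabla u_\pm\|_\infty\leq c(X)\|f\|_\infty$.
\end{theorem}

\Pf Let $A_\nabla(\Omega)$ be the closed subspace of $C_0(\R^{n+1},\R^{n+1})$
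formed by the gradients of $C^1$ functions harmonic in $\Omega$. For an
$\R^{n+1}$-valued measure $m$, consider the potential in divergence form
\[
Pm(x)={\rm Sc}\,\CC m(x)=\int K(x-y)\cdot dm(y),\qquad\Delta Pm={\rm div}\,m.
\]
If $m$ annihilates $A_\nabla(\Omega)$, then $Pm=0$ a.e. outside $\Omega$. This
follows by testing against $R\psi$, with $\psi$ real, bounded, compactly
supported and zero on $\Omega$. By duality, it is enough to find
$\gamma=\gamma(X)>0$ such that
\begin{equation}\label{mag}
|m-m_+|+|m-m_-|\geq\gamma|m|
\end{equation}
whenever $m$ is carried by $X$ and the functions $Pm_\pm$ are disjoint.

Suppose that \eqref{mag} fails with $\gamma=1/j$ for some $m^j,m^j_\pm$, and
put $\lambda_j=|m^j|$. The derivative of the left side with respect to
$\lambda_j$ is then less than $1/j$ on a set of positive $\lambda_j$-measure.
Choose $x_j$ in this set such that \eqref{diff} holds for $m^j$ and
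$\lambda_j$, with a unit vector $a_j$ as derivative. We may assume that
$a_j\to a$. Then Lemma \ref{blow} applies with $L={\rm Sc}$,
$\nu^j_\pm=m^j_\pm$ and $a_+=a_-=a$.

Let $Y=\B\cap{\rm supp}\,\mu$, which is not empty. Each $\mu_j$ is carried by
$(X-x_j)/r_j$. Passing to the limit, we see that every segment $I\subset\B$
contains a point at distance at least $\theta|I|$ from $Y$. Hence $Y$ has zero
Lebesgue measure. Moreover,
\begin{equation}\label{null}
\HH(Y\cap\Gamma)=0\quad\mbox{for every Lipschitz graph }\Gamma.
\end{equation}
Indeed, at a density point of $Y\cap\Gamma$ where $\Gamma$ has a tangent
plane, tangent segments of length $r$ would stay within $o(r)$ of $Y$.

Since $Y$ contains no segment, $a\cdot\nabla\mu\neq0$ in $\B$. Now
$\Delta V^j_\pm\to a\cdot\nabla\mu$, so by Lemma \ref{blow} both sequences
converge, to nonzero disjoint functions $V_\pm$. Each of them is the sum of
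$P(a\mu)$ and of a function harmonic in $\B$. Thus $h=V_+-V_-$ is harmonic in
$\B$. On each component of $\B\setminus Y$ both $V_\pm$ are harmonic, so one
of them vanishes identically. Let $E$ be the union of the components where
$V_-$ vanishes. Then $V_+=1_Eh$ and $V_-=(1_E-1)h$ a.e. In particular
$h\not\equiv0$, and $1_E$ is not a.e. constant in $\B$.

We claim that $E$ has locally finite perimeter in $G=\{h\neq0\}$. The argument
is in the spirit of \cite{BBM}. Let $T_t$ denote averaging over balls of
radius $t$. By the mean value property, $K-T_tK$ vanishes for $|x|>t$, and by
scaling its $L^1$ norm is $ct$. So $\|V_+-T_tV_+\|_{L^1(Z)}=O(t)$ for each
compact $Z\subset G$. As $h$ is smooth and bounded away from zero on $Z$, this
gives $\|1_E-T_t1_E\|_{L^1(Z)}=O(t)$. If $\varphi_t$ is a standard mollifier
supported in $B(0,t)$, then
\[
|\nabla(\varphi_t*1_E)(x)|\leq\frac ct\fint_{B(x,t)}|1_E(y)-1_E(x)|\,dy
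=\frac ct\,|1_E-T_t1_E|(x),
\]
where the equality holds because $1_E$ takes only the values $0$ and $1$. Thus
$\nabla(\varphi_t*1_E)$ is bounded in $L^1(Z)$, which proves the claim.

By De Giorgi's structure theorem \cite[Ch. 5]{EG}, the measure $|\nabla1_E|$
in $G$ is the restriction of $\HH$ to a subset of countably many Lipschitz
graphs. It is carried by $Y$, so it vanishes by \eqref{null}. Therefore $1_E$
is a.e. locally constant off the relatively closed set $Y\cap\{h=0\}$. The
zero set of $h$ is covered by the smooth hypersurfaces
$\{\partial^\alpha h=0,\ \nabla\partial^\alpha h\neq0\}$, so
$\HH(Y\cap\{h=0\})=0$, again by \eqref{null}. Such a set does not disconnect
$\B$. Hence $1_E$ is a.e. constant, a contradiction. \fin

Both decompositions have $L^p$ counterparts, in which the underlying measure
is arbitrary and $p=1$ is allowed.

\begin{theorem}\label{Lp}
Let $\Omega_\pm$ be disjoint open sets, let $\sigma$ be a finite positive
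measure on a closed set $X$, and let $1\leq p<\infty$. If the flat points in
$X$ have zero $\HH$-measure, then $L^p(\sigma,Cl)$ is the sum of the closures
of $A(\Omega_+)$ and $A(\Omega_-)$. If $X$ is porous on lines, then
$L^p(\sigma,\R^{n+1})$ is the sum of the closures of $A_\nabla(\Omega_+)$ and
$A_\nabla(\Omega_-)$.
\end{theorem}

\Pf Let $g,g_\pm\in L^{p'}(\sigma)$, where $1/p+1/p'=1$ and $g_\pm$ annihilate
the two spaces in question. Applying \eqref{pointwise} or \eqref{mag} to the
measures $g\sigma$ and $g_\pm\sigma$, we get
$|g-g_+|+|g-g_-|\geq\gamma|g|$ $\sigma$-a.e. Taking norms in $L^{p'}(\sigma)$,
we conclude by duality as before. \fin

\noindent{\bf Remark.} Unlike the Hardy-Hodge decomposition on a hyperplane,
these sums are not claimed to be direct. Also, porosity on lines is only a
sufficient condition in Theorem \ref{grad}. We do not know whether it is
enough that $X$ contain no rectifiable curve.

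\section{Two-phase issues for Newton potentials}\label{spot}

Consider two distributions of electric charge, of arbitrary sign, whose fields
are confined to disjoint regions of space. Where can both distributions be
present at once? Theorem \ref{main} shows that this happens only on
rectifiable surfaces, across which each field jumps as it does at the surface
of a conductor.

\begin{theorem}\label{newton}
Let $O\subset\R^{n+1}$ be open, and let $u_\pm\in L^1_\loc(O)$ be real
functions whose Laplacians are locally finite signed measures. Assume that
$u_+u_-=0$ a.e., or merely that $\nabla u_+$ and $\nabla u_-$ are disjoint.
Then $|\Delta u_+|\wedge|\Delta u_-|$ is mutually absolutely continuous with
$\HH|_J$, where $J$ is contained in countably many Lipschitz graphs. For each
$x\in J$ there are a unit vector $e$ and real numbers $\alpha_\pm\neq0$ such
that
\[
\nabla u_\pm(x+r\,\cdot)\to\alpha_\pm e\,1_{\{\pm y\cdot e>0\}}\quad
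\mbox{in }L^1_\loc\ \mbox{ as }r\to0.
\]
If three functions $u_1,u_2,u_3$ satisfy these assumptions pairwise, then
$|\Delta u_1|\wedge|\Delta u_2|\wedge|\Delta u_3|=0$.
\end{theorem}

\Pf Locally, $u_\pm$ is the sum of a Newton potential and a harmonic function,
so it lies in $W^{1,1}_\loc$. Its gradient thus vanishes a.e. on
$\{u_\pm=0\}$, and the fields $F_\pm=\nabla u_\pm$ are disjoint under either
assumption. As $DF_\pm=-\Delta u_\pm$, Theorem \ref{main} applies. Applying
$D$ to the first limit in \eqref{jump}, we find that $ep_\pm$ is real, so
$p_\pm$ is a real multiple of $e$. Finally, at almost every point for the
common part of three measures, we would obtain three pairwise complementary
half-spaces, which is impossible. \fin

Let $n\geq2$, and let $\omega_\pm$ be the harmonic measures of disjoint
domains $\Omega_\pm$, with poles $y_\pm$. The Newton potential of
$\omega_\pm-\delta_{y_\pm}$ vanishes outside $\Omega_\pm$, except on a polar
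set, which has zero Lebesgue measure. By Theorem \ref{newton}, any Borel set
on which $\omega_+$ and $\omega_-$ are mutually absolutely continuous contains
a rectifiable subset of full harmonic measure, on which both are mutually
absolutely continuous with $\HH$. This special case is the theorem of
\cite{AMTV}. In the same way, the last assertion of Theorem \ref{newton}
extends to signed charges the theorem of Tsirelson \cite{Ts,TV} that the
harmonic measures of three disjoint domains have no common part.

\end{document}
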